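\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\CC}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\lra}{\leftrightarrow}

\begin{document}

\title[The incipient infinite cluster of long-range percolation]
{The incipient infinite cluster of long-range percolation via a boundary Harnack principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the incipient infinite cluster of long-range percolation on $\Z^d$, for any kernel comparable to $|x|^{-d-\alpha}$ with $d\geq1$ and $\alpha\in(0,1)$.
More precisely, we show that the measure conditioned on a connection from $0$ to $V$ inside $\Omega$ has a unique limit as $V$ and $\Z^d\setminus\Omega$ recede to infinity and the parameter tends to its critical value.
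The sets $V$ and $\Omega$ may have any shape, and the non-mean-field range $d<3\alpha$ is included.

For $1\leq\alpha<d$, we obtain the same conclusion under a correlation length condition.
\end{abstract}

\maketitle

\section{Introduction and results}

In this note we construct the incipient infinite cluster of long-range percolation, in a range of parameters that reaches below the upper critical dimension.

The incipient infinite cluster (IIC) is critical percolation conditioned on the null event that the origin lies in an infinite cluster.
To define it, one has to show that the natural approximations of this conditioning converge, and that they have the same limit.
Kesten \cite{Kes86} did this in the plane; see also J\'arai \cite{Jar03}, and Basu-Sapozhnikov \cite{BS17} for two-dimensional slabs.
In high dimensions the IIC was constructed by van der Hofstad and J\'arai \cite{HJ04} with the lace expansion, and Chatterjee-Chinmay-Hanson-Sosoe \cite{CCHS25} later allowed general targets and obstacles in the conditioning.
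The closest result to ours is that of Heydenreich-van der Hofstad-Hulshof \cite{HHH14}, who used the lace expansion to treat sufficiently spread-out long-range models with $d>3\min\{\alpha,2\}$.

Our setting is the following.
Let $0<\alpha<d$, let $|x|$ be the sup norm on $\Z^d$, and let $B_r=\{x\in\Z^d:|x|\leq r\}$.
We fix a kernel $J(x)=J(-x)$, with $J(0)=0$ and
\begin{equation}\label{kernel}
0<\frac{\lambda}{|x|^{d+\alpha}}\leq J(x)\leq\frac{1}{|x|^{d+\alpha}}\qquad\textrm{for }x\neq0.
\end{equation}
Under $\PP_\beta$, each edge $\{x,y\}$ is open with probability $1-e^{-\beta J(x-y)}$, independently of the others.
(The upper constant in \eqref{kernel} has been absorbed into $\beta$.)
We write $K$ for the cluster of the origin and $\beta_c$ for the critical parameter.
An event is \emph{local} if it depends on finitely many edges.

When $\alpha<1$ and $d<3\alpha$, the critical exponents of this model differ from the mean-field ones \cite{BB24}.
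Hutchcroft \cite{Hut22,Hut25b} has obtained estimates in that range which are sharp up to constants.
Such estimates do not by themselves give convergence of conditioned measures, and the constructions of the IIC recalled above need either two-dimensional crossing estimates or mean-field behaviour.
We know of no earlier construction for long-range percolation with $d\leq3\alpha$.

We first state our result for the usual conditionings.

\begin{thm}\label{thm-IIC}
Let $d\geq1$ and $\alpha\in(0,1)$, and let $J$ satisfy \eqref{kernel}.
Then, there is a probability measure $\nu$, with $\nu(0\lra\infty)=1$, such that for every local event $F$
\[\begin{split}
\nu(F)&=\lim_{n\to\infty}\PP_{\beta_c}(F\mid 0\lra B_n^c)
=\lim_{|x|\to\infty}\PP_{\beta_c}(F\mid 0\lra x)
=\lim_{\beta\downarrow\beta_c}\PP_\beta(F\mid 0\lra\infty)\\
&=\lim_{\beta\uparrow\beta_c}\frac{\E_\beta\bigl[|K|\one_F\bigr]}{\E_\beta|K|}
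=\lim_{h\downarrow0}\frac{\E_{\beta_c}\bigl[(1-e^{-h|K|})\one_F\bigr]}{\E_{\beta_c}\bigl[1-e^{-h|K|}\bigr]}.
\end{split}\]
\end{thm}

For $d=1$ this covers every $\alpha$ for which the question arises, since the transition is discontinuous for $\alpha=1$ \cite{AN86} and absent for $\alpha>1$.

The restriction $\alpha<1$ enters only through one estimate.
Let $\tau_r(x)$ be the probability that $0\lra x$ in the model with parameter $\beta_c$ and truncated kernel
\[J_r=(J-r^{-d-\alpha})_+.\]
We will work under the condition
\begin{equation}\label{LR}
\sum_{x\in\Z^d}|x|\,\tau_r(x)\leq C_0\,r^{1+\alpha}\qquad\textrm{for all }r\geq1.
\end{equation}
It holds for all $\alpha<1$, by Lemma \ref{lem-LR} below.
By Markov's inequality and \eqref{two-point} below, it also holds whenever $\sum|x|^2\tau_r(x)\leq Cr^2\sum\tau_r(x)<\infty$.
This last bound is the correlation length condition used in \cite{Hut25b} to define the effectively long-range regime.

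Let us say that $(\beta,\Omega,V)$ is \emph{$N$-admissible} if
\[|\beta-\beta_c|\leq 1/N,\qquad B_N\subset\Omega\subset\Z^d,\qquad \varnothing\neq V\subset\Omega\setminus B_N.\]
Our starting point is a Harnack inequality for connection probabilities, in terms of the weight
\[w_r(y)=\frac{r^\alpha}{(r+|y|)^{d+\alpha}}.\]

\begin{thm}\label{thm-Harnack}
Let $0<\alpha<d$, and assume \eqref{kernel} and \eqref{LR}.
Let $r\geq1$, and let $N$ be large enough, depending on $r$.
Then, for every $N$-admissible $(\beta,\Omega,V)$, the function $u(y)=\PP_\beta(y\lra V\textrm{ in }\Omega)$ satisfies
\[C^{-1}\sum_y w_r(y)u(y)\leq u(0)\leq C\sum_y w_r(y)u(y).\]
Here $C$ is independent of $r$, $N$, $\beta$, $\Omega$, and $V$.
\end{thm}

Using a conditional form of this estimate at many scales, we obtain our main result.

\begin{thm}\label{thm-main}
Let $0<\alpha<d$, and assume \eqref{kernel} and \eqref{LR}.
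Then, there is a probability measure $\nu$, with $\nu(0\lra\infty)=1$, such that for every local event $F$
\[\lim_{N\to\infty}\ \sup_{(\beta,\Omega,V)}\bigl|\PP_\beta(F\mid 0\lra V\textrm{ in }\Omega)-\nu(F)\bigr|=0,\]
where the supremum is over all $N$-admissible triples.
\end{thm}

All the limits in Theorem \ref{thm-IIC} follow from Theorem \ref{thm-main}, so they hold for $1\leq\alpha<d$ as well whenever \eqref{LR} does.
We do not prove \eqref{LR} in that range.
We also give no rate of convergence, and we do not treat the conditioning on $\{|K|\geq n\}$.

Theorem \ref{thm-main} is a boundary Harnack principle.
Indeed, if $A_1$ and $A_2$ are connections to two distant targets and $\nu(F)>0$, it says that the quotient $\PP(A_1\mid F)/\PP(A_2\mid F)$ is almost independent of $F$.
The idea of the proof comes from the work of Ros-Oton and Serra \cite{RS19} on nonlocal elliptic equations.
They bound a nonnegative solution from above and from below by the \emph{same} weighted integral, so that no regularity of the domain is needed.
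A related factorization for stable processes is due to Bogdan-Kulczycki-Kwa\'snicki \cite{BKK08}.

For us, the irregular domain is the complement of the part of the cluster that has already been explored, and the weighted integral is $\sum w_ru$.
There is no equation and no comparison principle.
The upper bound comes from a last exit decomposition, and the lower bound from the Harris inequality and a three-point inequality of Gladkov \cite{Gla24}.
A martingale argument then takes the place of the iteration in \cite{RS19}.
The truncation $J_r$, and the use of Gladkov's inequality in this model, are taken from \cite{Hut25a,Hut25b}.

Section \ref{sec2} collects the tools that we need.
Theorem \ref{thm-Harnack} is proved in Section~\ref{sec3}, and Theorem \ref{thm-main} in Section \ref{sec4}.
Section \ref{sec5} contains the proof of Theorem \ref{thm-IIC} and some consequences.
The estimates for the truncated model are in the Appendix.

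\section{Preliminaries}
\label{sec2}

We realize $\PP_\beta$ by placing on each edge $\{x,y\}$ an independent Poisson process of rate $\beta$ on the interval $(0,J(x-y)]$.
We call its points \emph{links} between $x$ and $y$, and the position of a link in the interval is its \emph{mark}.
An edge is open if it carries a link.
The links with mark greater than $r^{-d-\alpha}$ form the model with kernel $J_r$, and they have length less than $r$.
The remaining links have kernel
\[J^r=\min\{J,r^{-d-\alpha}\}.\]
Since $r+|y|\leq(r+|y-a|)(1+|a|/r)$, we have
\begin{equation}\label{shift}
J^r(y-a)\leq Cr^{-\alpha}(1+|a|/r)^{d+\alpha}\,w_r(y).
\end{equation}

We use the Harris inequality (increasing functions are positively correlated) and the BK inequality (the probability that increasing events occur disjointly is at most the product of their probabilities); see \cite{Gri99}.
To apply them to events involving marks, one splits each edge into finitely many parallel edges.
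Paths are always self-avoiding.

The following facts about the critical point are known.

\begin{thm}\label{thm-known}
Let $0<\alpha<d$, and assume \eqref{kernel}. Then:
\begin{itemize}
\item[(a)] $0<\beta_c<\infty$, $\E_\beta|K|<\infty$ for $\beta<\beta_c$, and $\E_{\beta_c}|K|=\infty$ \cite{NS86,AB87,AN84}.
\item[(b)] $\PP_{\beta_c}(0\lra\infty)=0$ \cite{Ber02,Hut21}.
\item[(c)] For all $r\geq1$, by \cite{Hut22},
\begin{equation}\label{two-point}
\sum_{x\in B_r}\PP_{\beta_c}(0\lra x)\leq Cr^\alpha.
\end{equation}
\end{itemize}
\end{thm}

The links touching a finite set have finite total intensity.
Hence the probability of any event determined by them, such as $\{0\lra B_\rho^c\}$, is continuous in $\beta$.
Together with (b), this gives
\begin{equation}\label{arm}
\lim_{\rho\to\infty}\ \limsup_{\beta\to\beta_c}\ \PP_\beta(0\lra B_\rho^c)=0.
\end{equation}

Our second tool is the three-point inequality.

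\begin{thm}[\cite{Gla24}]\label{thm-Gladkov}
For independent bond percolation on a countable graph, with arbitrary edge probabilities, any three vertices satisfy
\[\PP(a\lra b\lra c)^2\leq 8\,\PP(a\lra b)\,\PP(a\lra c)\,\PP(b\lra c).\]
\end{thm}

As it is less standard, we recall Gladkov's argument.

\begin{proof}
We may assume that the graph is finite and the vertices are distinct.
Explore the configuration $\omega$ by depth-first search from $a$.
That is, query one at a time the edges from the current vertex to unvisited vertices, advance along the first open one, and backtrack when none is left.
Stop on reaching $b$ or $c$, and let $E_b$ be the event that the search stops at $b$.
By symmetry, it is enough to prove that
\begin{equation}\label{Gl1}
\PP(E_b,\,a\lra c)^2\leq2\,\PP(a\lra b)\,\PP(a\lra c)\,\PP(b\lra c).
\end{equation}

Let $S$ be the set of queried edges, and $\tilde\omega$ an independent copy of $\omega$.
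Let $\omega'$ agree with $\omega$ on $S$ and with $\tilde\omega$ elsewhere.
By Cauchy--Schwarz,
\[\PP(E_b,\,a\lra c)^2\leq\PP(a\lra b)\,\PP(E_b,\ a\lra c\textrm{ in both }\omega\textrm{ and }\omega').\]
On $E_b$ the search ends with an open path $\pi$ from $a$ to $b$, and every edge from a visited vertex outside $\pi$ to an unvisited vertex has been queried and found closed.
So, on the last event, each of $\omega$ and $\omega'$ joins $c$ to $\pi$ by unqueried edges, say at $v$ and $v'$.
At the cost of a factor $2$, we may assume that $v$ comes no later than $v'$ along $\pi$.
Then the following event $D$ occurs: there are an $\omega$-open path from $a$ to $c$ and an $\omega'$-open path from $b$ to $c$ with no common edge in $S$.

Define $D_k$ in the same way, with $S$ replaced by the first $k$ queried edges, also in the definition of $\omega'$.
Then $\PP(D_0)=\PP(a\lra c)\PP(b\lra c)$, and $D_k=D$ for large $k$.
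To compare $D_{k+1}$ with $D_k$, condition on the first $k$ queries, which determine the next edge $e$, and on $\omega,\tilde\omega$ outside $e$.
If $D_{k+1}$ can be realized without $e$, then $D_k$ holds.
Otherwise, either $D_{k+1}$ is impossible, or it holds exactly when $\omega(e)=1$, through two paths of which only one uses $e$.
In the latter case $D_k$ contains one of the events $\{\omega(e)=1\}$ and $\{\tilde\omega(e)=1\}$.
Thus $\PP(D_{k+1})\leq\PP(D_k)$, and \eqref{Gl1} follows.
\end{proof}

We finally state two lemmas on the truncated model, which are proved in the Appendix.
Estimates of this type appear in \cite{Hut25a,Hut25b} for smooth kernels.

\begin{lem}\label{lem-LR}
If $\alpha\in(0,1)$, then \eqref{LR} holds.
\end{lem}

From now on we assume \eqref{LR}, and we write $\PP=\PP_\beta$ with $|\beta-\beta_c|\leq1/N$.
Constants $c,C$ depend only on $d$, $\alpha$, and $J$.
The words ``for $N$ large'' allow a threshold that depends on all the radii and parameters fixed beforehand, but not on the admissible triple.

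We say that a link is \emph{$r$-short} if its mark is greater than $r^{-d-\alpha}$ and both its endpoints lie in $B_N$.
Let $K_r\subset B_N$ be the cluster of the origin in the graph of $r$-short links.

\begin{lem}\label{lem-moments}
Let $r\geq1$ and $p\geq0$. For $N$ large,
\begin{equation}\label{mom}
\E|K_r|\geq cr^\alpha,\qquad \E\sum_{a\in K_r}(1+|a|/r)^p\leq C_p\,r^\alpha,\qquad \E|K_r|^2\leq Cr^{\alpha+\frac{d+\alpha}{2}},
\end{equation}
and
\begin{equation}\label{avg}
\sum_y w_r(y)\,\PP(0\lra y)\leq Cr^{\alpha-d}.
\end{equation}
\end{lem}

\section{Proof of Theorem \ref{thm-Harnack}}
\label{sec3}

Fix an $N$-admissible triple, and denote
\[A_y=\{y\lra V\textrm{ in }\Omega\},\qquad A=A_0,\qquad u(y)=\PP(A_y),\qquad T_r=\sum_y w_r(y)u(y).\]
Thus $u=1$ on $V$ and $u=0$ outside $\Omega$.

Let $\F_r$ be the $\sigma$-field generated by the $r$-short links that touch $K_r$, with their marks.
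It increases with $r$, and it does not depend on $\Omega$ or $V$.
Given $\F_r$, all the other links still form a Poisson process with the original intensity.

An \emph{exit} is a link from some $a\in K_r$ to some $y\notin K_r$, and we say that it \emph{lands} at $y$.
Let $\CC$ be the set of vertices connected to $V$ in $\Omega\setminus K_r$.
Since $K_r\subset\Omega\setminus V$, looking at the last vertex of a path in $K_r$ gives
\begin{equation}\label{last-exit}
A=\{\textrm{some exit lands in }\CC\}.
\end{equation}
Given $\F_r$, the set $\CC$ is independent of the exits, and
\begin{equation}\label{C-bound}
\PP(y\in\CC\mid\F_r)\leq u(y).
\end{equation}

If $N\geq r^{d+\alpha+1}$, the conditional intensity of exits from $a$ to $y$ is at most
\begin{equation}\label{exit}
Cr^{-\alpha}(1+|a|/r)^{d+\alpha+1}\,w_r(y).
\end{equation}
Indeed, this intensity is $\beta J^r(y-a)$, except when $y\notin B_N$ and $J(y-a)>r^{-d-\alpha}$.
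In that case it is at most $\beta r^{d+\alpha}J^r(y-a)$, while $|a|>N-r$ gives $r^{d+\alpha}\leq1+|a|/r$.
In both cases \eqref{exit} follows from \eqref{shift}.

We can now prove the first half of the Harnack inequality.

\begin{lem}\label{lem-upper}
Let $r\geq1$, and $W_r=\sum_{a\in K_r}(1+|a|/r)^{d+\alpha+1}$.
For $N$ large,
\[\PP(A\mid\F_r)\leq Cr^{-\alpha}W_r\,T_r\qquad\textrm{and}\qquad u(0)\leq CT_r.\]
\end{lem}

\begin{proof}
By \eqref{last-exit}, $\PP(A\mid\F_r)$ is at most the conditional expectation of the number of exits landing in $\CC$.
We bound this by \eqref{C-bound} and \eqref{exit}.
Taking expectations and using \eqref{mom} gives the second inequality.
\end{proof}

For the second half, we single out some exits whose landing point does not depend on their starting point.
Let $L\geq1$ and $R=Lr$.
An exit from $a$ to $y$ is \emph{special} if $a\in B_R$ and its mark is at most
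\[\lambda(R+|y|)^{-d-\alpha}=\lambda R^{-\alpha}w_R(y).\]
By \eqref{kernel}, this number is at most $J^r(y-a)$.
Hence, given $\F_r$, the special exits from any $a\in K_r\cap B_R$ to any $y\notin K_r$ have intensity exactly $\kappa w_R(y)$, where
\[\kappa=\beta\lambda R^{-\alpha}.\]
Let $H$ be the event that $A$ occurs and all the exits landing in $\CC$ are special.

The next lemma says that $\PP(H\mid\F_r)$ is nearly the product of a function of the cluster and a function of $(\Omega,V)$.

\begin{lem}\label{lem-lower}
Let $r,L\geq1$, and $\gamma=\min\{1,(d-\alpha)/4\}$.
For $N$ large,
\[\PP(H\mid\F_r)\leq\kappa T_R|K_r|\qquad\textrm{and}\qquad \PP(H)\geq\kappa T_R\bigl(\E|K_r|-Cr^\alpha L^{-\gamma}\bigr).\]
In particular,
\begin{equation}\label{factor}
\E\Bigl|\PP(H\mid\F_r)-\kappa T_R|K_r|\Bigr|\leq CL^{-\alpha-\gamma}\,T_R.
\end{equation}
\end{lem}

\begin{proof}
Let $Z=|K_r\cap B_R|$.
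Given $\F_r$ and $\CC$, the numbers of special and of non-special exits landing in $\CC$ are independent Poisson variables.
The first has mean
\[s=\kappa Z\sum_{y\in\CC}w_R(y),\]
and we call $s'$ the mean of the second.
Then $\PP(H\mid\F_r,\CC)=e^{-s'}(1-e^{-s})$, which lies between $se^{-s-s'}$ and $s$.
The upper bound and \eqref{C-bound} give the first assertion.

For the second one, note that $e^{-s-s'}=\PP(A^c\mid\F_r,\CC)$.
Moreover, on $A^c$ no vertex of $K_r$ is connected to $V$ in $\Omega$, so $y\in\CC$ if and only if $A_y$ occurs.
Therefore
\begin{equation}\label{low1}
\PP(H)\geq\E[s\one_{A^c}]=\kappa\sum_y w_R(y)\,\E\bigl[Z\one_{A_y\setminus A}\bigr].
\end{equation}
Set $m=r^{\frac{d+\alpha}{2}}L^{\frac{d-\alpha}{4}}$.
The function $Z\wedge m$ is increasing, so the Harris inequality yields
\begin{equation}\label{low2}
\E\bigl[Z\one_{A_y\setminus A}\bigr]\geq\E[Z\wedge m]\,u(y)-m\,\PP(A\cap A_y).
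\end{equation}
By \eqref{mom},
\begin{equation}\label{low3}
\E[Z\wedge m]\geq\E|K_r|-\E|K_r\setminus B_R|-\frac{\E|K_r|^2}{m}\geq\E|K_r|-Cr^\alpha L^{-\gamma}.
\end{equation}

It remains to estimate $\pi(y)=\PP(A\cap A_y)$, which vanishes for $y\notin\Omega$.
We apply Theorem \ref{thm-Gladkov} in the graph on $\Omega$ in which $V$ is identified to a single vertex.
There, $0$ and $y$ are connected with probability at most $\PP(0\lra y)+\pi(y)$.
Thus $\pi(y)^2\leq8u(0)u(y)\bigl(\PP(0\lra y)+\pi(y)\bigr)$, and hence
\[\pi(y)\leq\sqrt{8u(0)u(y)\PP(0\lra y)}+8u(0)u(y).\]
For $N$ large we have $u(0)\leq CT_R$ by Lemma \ref{lem-upper}, and $u(0)\leq R^{-\frac{d-\alpha}{2}}$ by \eqref{arm}.
So, by Cauchy--Schwarz and \eqref{avg},
\begin{equation}\label{low4}
\sum_y w_R(y)\pi(y)\leq C\sqrt{u(0)\,T_R\,R^{\alpha-d}}+8u(0)T_R\leq CR^{-\frac{d-\alpha}{2}}\,T_R.
\end{equation}
Since $mR^{-\frac{d-\alpha}{2}}\leq r^\alpha L^{-\gamma}$, the second assertion follows from \eqref{low1}--\eqref{low4}.
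\end{proof}

The two halves now combine.

\begin{proof}[Proof of Theorem \ref{thm-Harnack}]
The upper bound is in Lemma \ref{lem-upper}.
For the lower bound, recall that $\E|K_r|\geq cr^\alpha$, and apply Lemma \ref{lem-lower} with $L$ equal to a large constant.
This gives $u(0)\geq\PP(H)\geq cT_{Lr}$.
Since $w_{Lr}\geq L^{-d}w_r$, we get $u(0)\geq cT_r$.
\end{proof}

\section{Proof of Theorem \ref{thm-main}}
\label{sec4}

The event $H$ depends on $\Omega$ and $V$.
In order to compare two targets, we first show that it can be recognized at a larger scale without knowing the target.

\begin{lem}\label{lem-G}
Given $r,L\geq1$, there is $r'>r$ with the following property.
For $N$ large there is an event $G\in\F_{r'}$, which does not depend on $\Omega$ or $V$, such that
\begin{equation}\label{G-est}
\E\left|L^\alpha\,\frac{\PP(A\cap G\mid\F_r)}{\PP(A)}-b\,r^{-\alpha}|K_r|\right|\leq CL^{-\gamma}.
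\end{equation}
Here $b=\beta\lambda T_{Lr}/u(0)$, and $c\leq b\leq C$.
\end{lem}

\begin{proof}
The bounds on $b$ are those of Theorem \ref{thm-Harnack}.
Let $R=Lr<\rho<r'$, with $\rho$ and $r'$ to be chosen.
Exits and the set $\CC$ still refer to the scale $r$.
Let $K^*$ be the cluster of the origin in the graph of those $r'$-short links which are not special exits, and set
\[G=\{K^*\subset B_\rho\}.\]
This event belongs to $\F_{r'}$.
We claim that $A\cap G$ is close to $H$.

Assume first that $H$ occurs and $G$ does not.
Then there is a path in $B_N$ from $0$ to $B_\rho^c$ that uses no special exit.
It cannot meet $\CC$, for otherwise its last exit before doing so would be a non-special exit landing in $\CC$.
There is also a special exit, from some $a\in B_R$ to some $y$, and a path in $\CC$ from $y$ to $V$.
These three objects use different edges.
By the BK inequality and Theorem \ref{thm-Harnack},
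\[\PP(H\setminus G)\leq\PP(0\lra B_\rho^c)\,|B_R|\,\kappa T_R\leq CR^d\,\PP(0\lra B_\rho^c)\,u(0).\]

Assume next that $A\cap G$ occurs and $H$ does not.
Then some path from $0$ to $V$ in $\Omega$ uses no special exit.
Since $V\cap B_N=\varnothing$, this path has a first link that is not $r'$-short, going from some $a\in K^*\subset B_\rho$ to some $y$.
If $N\geq\rho+r'$, the mark of this link is at most $(r')^{-d-\alpha}$.
The rest of the path joins $y$ to $V$ without using the edge $\{a,y\}$.
By \eqref{shift} and Theorem \ref{thm-Harnack} at scale $r'$,
\[\PP\bigl((A\cap G)\setminus H\bigr)\leq\beta\sum_{a\in B_\rho}\sum_yJ^{r'}(y-a)u(y)\leq C\rho^d(r')^{-\alpha}u(0).\]

We now choose $\rho$ by means of \eqref{arm}, and then $r'$, so that both probabilities are at most $L^{-\alpha-\gamma}u(0)$ for $N$ large.
Since $L^\alpha\kappa T_R/u(0)=b\,r^{-\alpha}$, the estimate \eqref{G-est} follows from \eqref{factor}.
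\end{proof}

We can now show that the quotient of two conditional connection probabilities is almost constant.

\begin{lem}\label{lem-quotient}
Let $r_0\geq1$ and $\varepsilon>0$.
Let $(\beta,\Omega_1,V_1)$ and $(\beta,\Omega_2,V_2)$ be $N$-admissible, and set
\[A^i=\{0\lra V_i\textrm{ in }\Omega_i\},\qquad X^i_r=\frac{\PP(A^i\mid\F_r)}{\PP(A^i)}.\]
Then, for $N$ large, $\E|X^1_{r_0}-X^2_{r_0}|\leq\varepsilon$.
\end{lem}

\begin{proof}
Fix $L\geq1$ and an integer $k\geq L^{2\alpha+2\gamma}$.
Define $r_0<r_1<\dots<r_k$ by letting $r_{j+1}$ be the radius given by Lemma \ref{lem-G} for $r=r_j$.
We take $N$ so large that the previous results apply at all these scales.

Let $Y_r=X^1_r+X^2_r$, which is positive, and
\[q_r=\frac{X^1_r}{Y_r},\qquad \mathbb Q=\tfrac12\PP(\,\cdot\mid A^1)+\tfrac12\PP(\,\cdot\mid A^2).\]
The density of $\mathbb Q$ on $\F_r$ is $Y_r/2$, so $q_r$ is a $\mathbb Q$-martingale with values in $[0,1]$.
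By orthogonality of increments,
\[\sum_{j=0}^{k-1}\E_{\mathbb Q}(q_{r_{j+1}}-q_{r_j})^2\leq1.\]
Hence there is a $j$ such that $r=r_j$ and $r'=r_{j+1}$ satisfy
\[\E\bigl|X^1_{r'}-q_rY_{r'}\bigr|=2\,\E_{\mathbb Q}|q_{r'}-q_r|\leq2k^{-1/2}\leq2L^{-\alpha-\gamma}.\]

Let $G\in\F_{r'}$ be the event of Lemma \ref{lem-G}, and $b_1,b_2$ the numbers associated with the two triples.
We multiply $X^1_{r'}-q_rY_{r'}$ by $L^\alpha\one_G$ and condition on $\F_r$.
Since
\[\E[X^i_{r'}\one_G\mid\F_r]=\frac{\PP(A^i\cap G\mid\F_r)}{\PP(A^i)},\]
we deduce from \eqref{G-est} that
\[\E\Bigl[r^{-\alpha}|K_r|\,\bigl|b_1-q_r(b_1+b_2)\bigr|\Bigr]\leq CL^{-\gamma}.\]
Thus, with the deterministic number $\theta=b_1/(b_1+b_2)$,
\begin{equation}\label{q1}
\E\bigl[r^{-\alpha}|K_r|\,|q_r-\theta|\bigr]\leq CL^{-\gamma}.
\end{equation}

On the other hand, Lemma \ref{lem-upper} and the lower bound in Theorem \ref{thm-Harnack} give $Y_r\leq Cr^{-\alpha}W_r$.
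By Cauchy--Schwarz and \eqref{mom},
\[\E\frac{W_r^2}{|K_r|}\leq\E\sum_{a\in K_r}(1+|a|/r)^{2(d+\alpha+1)}\leq Cr^\alpha.\]
Using Cauchy--Schwarz again, together with \eqref{q1} and $|q_r-\theta|\leq1$, we find
\[\E|X^1_r-\theta Y_r|\leq C\,\E\bigl[r^{-\alpha}W_r|q_r-\theta|\bigr]\leq CL^{-\gamma/2}.\]
As $\E X^1_r=1$ and $\E Y_r=2$, this forces $|1-2\theta|\leq CL^{-\gamma/2}$.
Consequently,
\[\E|X^1_{r_0}-X^2_{r_0}|\leq\E|X^1_r-X^2_r|=\E|2X^1_r-Y_r|\leq CL^{-\gamma/2}.\]
It only remains to choose $L$ large.
\end{proof}

The last step is to pass from $\F_r$ to local events.

\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $F$ depend only on edges with both endpoints in $B_\sigma$, and let $r\geq\sigma\geq1$.
Given an admissible triple, let $A'\subset A$ be the event that some exit lands at a vertex connected to $V$ in $\Omega\setminus(K_r\cup B_\sigma)$.
Given $\F_r$, this event involves only edges with an endpoint outside $B_\sigma$, so it is conditionally independent of $F$.
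Hence
\[\bigl|\E\bigl[(\one_F-\PP(F\mid\F_r))\one_A\bigr]\bigr|\leq\PP(A\setminus A').\]
On $A\setminus A'$, some exit lands at a vertex $y$ which is joined to $V$ by a path in $\Omega\setminus K_r$ that visits $B_\sigma$.
By \eqref{exit} and the BK inequality,
\[\PP(A\setminus A')\leq Cr^{-\alpha}\,\E W_r\sum_{z\in B_\sigma}\sum_yw_r(y)\,\PP(y\lra z)\,u(z).\]
For $z\in B_\sigma$ we have $w_r(y)\leq Cw_r(y-z)$.
We also have $u(z)\leq C_\sigma u(0)$, by the Harris inequality applied to the edge $\{0,z\}$.
So \eqref{mom} and \eqref{avg} give, for $N$ large,
\[\left|\PP(F\mid A)-\E\left[\PP(F\mid\F_r)\,\frac{\PP(A\mid\F_r)}{\PP(A)}\right]\right|\leq C_\sigma r^{\alpha-d}.\]
We take $r$ large and then apply Lemma \ref{lem-quotient}. This shows that
\[\delta_N:=\sup\bigl|\PP_\beta(F\mid A^1)-\PP_\beta(F\mid A^2)\bigr|\longrightarrow0\qquad\textrm{as }N\to\infty,\]
where the supremum is over pairs of $N$-admissible triples with the same $\beta$.

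In particular, $\PP_{\beta_c}(F\mid0\lra B_N^c)$ is a Cauchy sequence.
Its limit $\nu(F)$ defines a probability measure, by Kolmogorov's extension theorem.
Now let $(\beta_n,\Omega_n,V_n)$ be $N_n$-admissible, with $N_n\to\infty$.
For fixed $N$ we compare it with $(\beta_n,\Z^d,B_N^c)$.
Since $\PP_\beta(F\mid0\lra B_N^c)$ is continuous in $\beta$, we get
\[\limsup_{n\to\infty}\bigl|\PP_{\beta_n}(F\mid0\lra V_n\textrm{ in }\Omega_n)-\nu(F)\bigr|\leq2\delta_N.\]
Letting $N\to\infty$ proves the uniform convergence.

Finally, let $\rho\geq2\sigma$, and let $F$ be the local event that $0$ is not connected to $B_\sigma^c$ inside $B_\rho$.
On $F\cap A$, a path from $0$ to $V$ must first leave $B_\sigma$ by jumping to $B_\rho^c$.
So, for $N$ large,
\[\PP(F\cap A)\leq\beta\sum_{a\in B_\sigma}\sum_{|y|>\rho}J(y-a)u(y)\leq C\sigma^d\rho^{-\alpha}T_\rho\leq C\sigma^d\rho^{-\alpha}u(0).\]
Thus $\nu(F)\leq C\sigma^d\rho^{-\alpha}$.
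Letting $\rho\to\infty$ gives $\nu(0\lra B_\sigma^c)=1$ for every $\sigma$, that is, $\nu(0\lra\infty)=1$.
\end{proof}

\section{Other conditionings and some consequences}
\label{sec5}

The uniformity in Theorem \ref{thm-main} allows us to take limits and averages of targets.

\begin{proof}[Proof of Theorem \ref{thm-IIC}]
By Lemma \ref{lem-LR}, Theorem \ref{thm-main} applies.
We take $\Omega=\Z^d$.
The first two limits are the cases $V=B_n^c$ and $V=\{x\}$.
The third one follows because, for each $\beta>\beta_c$,
\[\PP_\beta(F\mid0\lra\infty)=\lim_{n\to\infty}\PP_\beta(F\mid0\lra B_n^c).\]

The fourth expression is the average of $\PP_\beta(F\mid0\lra x)$ with weights $\PP_\beta(0\lra x)/\E_\beta|K|$.
For fixed $N$, the points $x\in B_N$ have total weight at most $|B_N|/\E_\beta|K|$.
This tends to zero as $\beta\uparrow\beta_c$, by Theorem \ref{thm-known}(a) and monotone convergence.

For the last one, let $V$ contain each vertex independently with probability $1-e^{-h}$.
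The expression is then an average of $\PP_{\beta_c}(F\mid0\lra V)$ over $V$.
The sets $V$ that meet $B_N$ have total weight at most $h|B_N|/\E_{\beta_c}[1-e^{-h|K|}]$, which tends to zero because $\E_{\beta_c}|K|=\infty$.
\end{proof}

We also obtain a ratio limit theorem and two properties of the IIC.

\begin{cor}\label{cor}
Under the assumptions of Theorem \ref{thm-main}, the following hold.
\begin{itemize}
\item[(a)] For each $x\in\Z^d$, we have $u(x)/u(0)\to1$ as $N\to\infty$, uniformly over $N$-admissible triples.
In particular,
\[\lim_{|z|\to\infty}\frac{\PP_{\beta_c}(x\lra z)}{\PP_{\beta_c}(0\lra z)}=1.\]
\item[(b)] $\sum_{x\in B_r}\nu(0\lra x)\leq Cr^{\frac{d+\alpha}{2}}$ for all $r\geq1$.
\item[(c)] Almost surely under $\nu$, there is exactly one infinite cluster, and it has one end.
\end{itemize}
\end{cor}

When $d<3\alpha$, the exponent in (b) is smaller than the mean-field value $2\alpha$.

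\begin{proof}
(a) Let $x\neq0$, and let $F$ be the event that $\{0,x\}$ is open.
Then $F\cap A_0=F\cap A_x$ for $N\geq|x|$.
The map $y\mapsto x-y$ preserves $\PP_\beta$ and $F$, and sends $N$-admissible triples to $(N-|x|)$-admissible ones.
So both $\PP(F\mid A_0)$ and $\PP(F\mid A_x)$ tend to $\nu(F)$, which is positive by the Harris inequality.
Their quotient is $u(x)/u(0)$.

(b) By Theorem \ref{thm-Gladkov} and (a), for every $\rho$,
\[\nu(0\lra x\textrm{ in }B_\rho)\leq\limsup_{|z|\to\infty}\PP_{\beta_c}(0\lra x\mid0\lra z)\leq\sqrt{8\,\PP_{\beta_c}(0\lra x)}.\]
We let $\rho\to\infty$, sum over $x\in B_r$, and use Cauchy--Schwarz and \eqref{two-point}.

(c) Let $\sigma<\rho<\rho'$, and let $F$ be the event that $B_{\rho'}$ contains two vertex-disjoint open paths from $B_\sigma$ to $B_\rho^c$.
On $F\cap A$, follow a path from $V$ to $0$ until it first meets $B_\sigma$ or one of these two paths.
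This shows that $\{B_\sigma\lra V\textrm{ in }\Omega\}$ and $\{B_\sigma\lra B_\rho^c\}$ occur disjointly.
By the BK inequality and (a),
\[\nu(F)\leq|B_\sigma|\,\PP_{\beta_c}(B_\sigma\lra B_\rho^c).\]
Letting $\rho'\to\infty$ and then $\rho\to\infty$, we see that almost surely the complement of a finite set cannot contain two infinite open components.
\end{proof}

\section{Appendix: Estimates for the truncated model}

We prove here Lemmas \ref{lem-LR} and \ref{lem-moments}.
The first proof averages the finite-size criterion of Duminil-Copin and Tassion \cite{DT16} over the size of the box, as in \cite{BB24}.

\begin{proof}[Proof of Lemma \ref{lem-LR}]
For an integer $n\geq1$, let
\[\phi(n)=\beta_c\sum_{a\in B_n}\sum_{y\notin B_n}\tau_r(a)J_r(y-a).\]
A given pair $(a,y)$ contributes for at most $|y-a|$ values of $n$.
So, by \eqref{two-point} and since $\alpha<1$,
\[\sum_{n=1}^M\phi(n)\leq\beta_c\sum_{a\in B_M}\tau_r(a)\sum_z|z|J_r(z)\leq CM^\alpha r^{1-\alpha}.\]
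Taking $M$ to be a large multiple of $r$, we find $n\leq Cr$ with $\phi(n)\leq\frac12$.

Let $f=\tau_r\one_{B_n}$ and $g=\beta_c(f*J_r)\one_{B_n^c}$.
Then $g$ has mass $\phi(n)$ and is supported in $B_{n+r}$.
The BK inequality, applied at the first edge of a path that leaves $B_n$, gives $\tau_r\leq f+g*\tau_r$.
As $\tau_r\leq1$, we may iterate to get $\tau_r\leq\sum_{k\geq0}g^{*k}*f$.
Therefore,
\[\sum_x|x|\tau_r(x)\leq\sum_{k\geq0}2^{-k}(k+1)(n+r)\sum_xf(x)\leq Cr^{1+\alpha}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-moments}]
Let $f$ and $f'$ be the two-point functions of two translation-invariant models with link intensities $I\leq I'$.
Cutting a path at the additional links, the BK inequality gives
\begin{equation}\label{expansion}
f'\leq\sum_{k\geq0}\bigl(f*(I'-I)\bigr)^{*k}*f.
\end{equation}

We start at $\beta=\beta_c$, in the whole lattice.
Let $\chi_r=\sum_x\tau_r(x)$.
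By \eqref{two-point} and \eqref{LR}, $\chi_r\leq Cr^\alpha$.
Since $\E_{\beta_c}|K|=\infty$, \eqref{expansion} with $I=\beta_cJ_r$ and $I'=\beta_cJ$ forces $\beta_c\chi_r\sum J^r\geq1$.
Thus
\begin{equation}\label{chi}
cr^\alpha\leq\chi_r\leq Cr^\alpha.
\end{equation}

We next bound $M_p(r)=\sum_x|x|^p\tau_r(x)$ for large integers $p$.
Let $\bar r=(1+\delta)r$, with $\delta\in(0,1)$.
The function $J_{\bar r}-J_r$ is supported in $B_{2r}$ and bounded by $C\delta r^{-d-\alpha}$.
So we can fix $\delta$, independently of $r$ and $p$, such that $\beta_c\chi_r\sum(J_{\bar r}-J_r)\leq\frac12$.
Let $U$ have law $\tau_r/\chi_r$, and let $\xi,\xi_0,\xi_1,\dots$ be independent copies of $|U|+2r$.
By \eqref{expansion},
\[M_p(\bar r)\leq\chi_r\sum_{k\geq0}2^{-k}\,\E(\xi_0+\dots+\xi_k)^p.\]
By log-convexity of moments, each mixed monomial in the expansion of the power has expectation at most $\E\xi\,\E\xi^{p-1}$.
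Moreover, $\E\xi\leq Cr$ by \eqref{LR} and \eqref{chi}.
Since $\sum_k(k+1)2^{-k}=4$, Young's inequality gives
\[M_p(\bar r)\leq\chi_r\bigl(4\,\E\xi^p+C_p\,r\,\E\xi^{p-1}\bigr)\leq5M_p(r)+C_p\,r^{p+\alpha}.\]
We take $p$ so large that $(1+\delta)^p\geq10$, and iterate from $M_p(1)=0$.
As $M_p$ is nondecreasing, this yields $M_p(r)\leq C_pr^{p+\alpha}$ for all $r\geq1$.
Together with \eqref{chi}, we obtain for every $p\geq0$
\begin{equation}\label{norm}
\|\tau_r\|_p:=\sum_x(1+|x|/r)^p\,\tau_r(x)\leq C_p\,r^\alpha.
\end{equation}

Now let $|\beta-\beta_c|\leq1/N$, and let $f$ be the two-point function for the intensity $(\beta_c+1/N)J_r$.
The norm in \eqref{norm} is submultiplicative under convolution.
So \eqref{expansion} gives $\|f\|_p\leq2\|\tau_r\|_p$ for $N$ large, which proves the second bound in \eqref{mom}.
The first bound follows from \eqref{chi}, because $\E_{\beta_c-1/N}|K_r|$ increases to $\chi_r$ as $N\to\infty$.
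For the third one, Theorem \ref{thm-Gladkov} and Cauchy--Schwarz give
\[\E|K_r|^2\leq\sum_{x,z}\sqrt{8f(x)f(x+z)f(z)}\leq\sqrt8\,\|f\|_0\sum_z\sqrt{f(z)}\leq Cr^{\alpha}\,r^{d/2}\|f\|_{d+1}^{1/2},\]
and the right hand side is at most $Cr^{\alpha+\frac{d+\alpha}{2}}$.

Finally, \eqref{avg} holds at $\beta=\beta_c$, by summing \eqref{two-point} over dyadic annuli.
For every $\rho$ we have
\[\PP_\beta(0\lra y)\leq\PP_\beta(0\lra y\textrm{ in }B_\rho)+\PP_\beta(0\lra B_\rho^c),\]
so \eqref{arm} gives $\limsup_{\beta\to\beta_c}\PP_\beta(0\lra y)\leq\PP_{\beta_c}(0\lra y)$.
Since $w_r$ is summable, \eqref{avg} holds for $N$ large.
\end{proof}

\begin{thebibliography}{CCHS25}

\bibitem[AB87]{AB87} M. Aizenman, D. Barsky, \emph{Sharpness of the phase transition in percolation models}, Comm. Math. Phys. 108 (1987), 489-526.

\bibitem[AN84]{AN84} M. Aizenman, C. Newman, \emph{Tree graph inequalities and critical behavior in percolation models}, J. Stat. Phys. 36 (1984), 107-143.

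\bibitem[AN86]{AN86} M. Aizenman, C. Newman, \emph{Discontinuity of the percolation density in one dimensional $1/|x-y|^2$ percolation models}, Comm. Math. Phys. 107 (1986), 611-647.

\bibitem[BS17]{BS17} D. Basu, A. Sapozhnikov, \emph{Kesten's incipient infinite cluster and quasi-multiplicativity of crossing probabilities}, Electron. Commun. Probab. 22 (2017).

\bibitem[BB24]{BB24} J. B\"aumler, N. Berger, \emph{Isoperimetric lower bounds for critical exponents for long-range percolation}, Ann. Inst. Henri Poincar\'e Probab. Stat. 60 (2024).

\bibitem[Ber02]{Ber02} N. Berger, \emph{Transience, recurrence and critical behavior for long-range percolation}, Comm. Math. Phys. 226 (2002), 531-558.

\bibitem[BKK08]{BKK08} K. Bogdan, T. Kulczycki, M. Kwa\'snicki, \emph{Estimates and structure of $\alpha$-harmonic functions}, Probab. Theory Related Fields 140 (2008), 345-381.

\bibitem[CCHS25]{CCHS25} S. Chatterjee, P. Chinmay, J. Hanson, P. Sosoe, \emph{Robust construction of the incipient infinite cluster in high dimensional critical percolation}, preprint arXiv (2025).

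\bibitem[DT16]{DT16} H. Duminil-Copin, V. Tassion, \emph{A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model}, Comm. Math. Phys. 343 (2016), 725-745.

\bibitem[Gla24]{Gla24} N. Gladkov, \emph{Percolation inequalities and decision trees}, preprint arXiv (2024).

\bibitem[Gri99]{Gri99} G. Grimmett, \emph{Percolation}, 2nd ed., Springer, 1999.

\bibitem[HHH14]{HHH14} M. Heydenreich, R. van der Hofstad, T. Hulshof, \emph{High-dimensional incipient infinite clusters revisited}, J. Stat. Phys. 155 (2014), 966-1025.

\bibitem[HJ04]{HJ04} R. van der Hofstad, A. J\'arai, \emph{The incipient infinite cluster for high-dimensional unoriented percolation}, J. Stat. Phys. 114 (2004), 625-663.

\bibitem[Hut21]{Hut21} T. Hutchcroft, \emph{Power-law bounds for critical long-range percolation below the upper-critical dimension}, Probab. Theory Related Fields 181 (2021), 533-570.

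\bibitem[Hut22]{Hut22} T. Hutchcroft, \emph{Sharp hierarchical upper bounds on the critical two-point function for long-range percolation on $\Z^d$}, J. Math. Phys. 63 (2022), 113301.

\bibitem[Hut25a]{Hut25a} T. Hutchcroft, \emph{Critical long-range percolation I: High effective dimension}, preprint arXiv (2025).

\bibitem[Hut25b]{Hut25b} T. Hutchcroft, \emph{Critical long-range percolation II: Low effective dimension}, preprint arXiv (2025).

\bibitem[Jar03]{Jar03} A. J\'arai, \emph{Incipient infinite percolation clusters in 2D}, Ann. Probab. 31 (2003), 444-485.

\bibitem[Kes86]{Kes86} H. Kesten, \emph{The incipient infinite cluster in two-dimensional percolation}, Probab. Theory Related Fields 73 (1986), 369-394.

\bibitem[NS86]{NS86} C. Newman, L. Schulman, \emph{One dimensional $1/|j-i|^s$ percolation models: the existence of a transition for $s\leq2$}, Comm. Math. Phys. 104 (1986), 547-571.

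\bibitem[RS19]{RS19} X. Ros-Oton, J. Serra, \emph{The boundary Harnack principle for nonlocal elliptic operators in non-divergence form}, Potential Anal. 51 (2019), 315-331.

\end{thebibliography}

\end{document}
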